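\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rems}[thm]{Remarks}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\D}{\mathbb{D}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\S}{\mathbb{S}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}

\title{Rigid isotopy classes of random real plane curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

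\begin{abstract}
The nonsingular real plane curves of degree $d$ fall into chambers of the complement of the discriminant, and one arrangement of ovals can occur in several chambers. We prove that, outside a set of Kostlan measure $\exp(-cd/(\ln d)^2)$, two curves with isotopic real loci lie in the same chamber. We also prove that the chamber of a random curve has measure $\exp(-(h+o(1))d)$ for a constant $h>0$, so that $\exp((h+o(1))d)$ chambers carry almost all of the measure. The first result rests on a deterministic theorem: two isotopic curves of degree $m$ with condition number at most $e^N$, where $N\geq m$, become rigidly isotopic in degree $O(N\ln N)$.
\end{abstract}

\section{Introduction}

\paragraph*{Framework.}
Let $V_d$ be the space of real homogeneous polynomials of degree $d$ in three variables, which we call \emph{forms}. A non-zero form $P$ defines a real plane curve, with real locus $Z(P)\subset\R\P^2$. The connected components of the set of nonsingular curves in $\P(V_d)$ are called \emph{chambers}, and two curves in the same chamber are \emph{rigidly isotopic}. Two curves are \emph{isotopic} if an isotopy of $\R\P^2$ carries one real locus onto the other.

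The first part of Hilbert's sixteenth problem, as it is now understood, asks for the classification of curves under these two relations. They differ from degree $5$ on \cite{Rok}. In degree $6$ there are $56$ isotopy classes and $64$ chambers \cite{Nik}, and the chambers are not classified in degree $7$ or higher. The number of isotopy classes grows like $\exp(\Theta(d^2))$ \cite{OK}, which makes it natural to ask about most curves instead of all of them (see \cite{Ler}).

Let $\mu_d$ be the Kostlan measure, that is the law of
\[
f_d=\sum_{|\alpha|=d}a_\alpha\sqrt{\tbinom d\alpha}\,X^\alpha ,
\]
where the $a_\alpha$ are independent standard Gaussian variables. This is the planar case of the basic example of Letendre \cite{Let}, who showed that the volume of a random real algebraic submanifold concentrates around its mean. Our purpose is to describe the chamber in which the random curve lies.

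\paragraph*{Statement of the results.}
Our main result classifies almost all curves of large degree up to rigid isotopy.

\begin{thm}\label{thm main}
There exists $c>0$ such that, for every large $d$, there is a set $\Omega_d\subset V_d$ of nonsingular curves with
\[
\mu_d(\Omega_d)\geq1-\exp\left(-\frac{c\,d}{(\ln d)^2}\right)
\]
in which any two isotopic curves are rigidly isotopic.
\end{thm}

The second result gives the size of a typical chamber. Let $\mathcal C(P)$ and $\mathcal I(P)$ denote the chamber and the isotopy class of $P$, seen as cones in $V_d$.

\begin{thm}\label{thm entropy}
There exists $h\in(0,+\infty)$ such that, in probability as $d\to+\infty$,
\[
-\frac1d\ln\mu_d\big(\mathcal C(f_d)\big)\longrightarrow h
\qquad\text{and}\qquad
-\frac1d\ln\mu_d\big(\mathcal I(f_d)\big)\longrightarrow h .
\]
\end{thm}

We deduce Theorem~\ref{thm main} from a deterministic statement. We identify forms with their restrictions to the unit sphere $\S^2$, so that $V_m\subset V_{m+2}$ through multiplication by $X_1^2+X_2^2+X_3^2$. For a $\mathcal C^1$ function $u$, we set
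\[
\kappa(u)=\inf\big(|u|+|\nabla u|\big),
\]
the infimum being taken over the domain of $u$. A form is \emph{regular} if $\kappa>0$, and a \emph{regular path} is a continuous path of regular forms.

\begin{thm}\label{thm stable}
There exists $C>0$ with the following property. Let $N\geq m\geq2$ and let $P,P'\in V_m\setminus\{0\}$ satisfy $\kappa(P)\geq e^{-N}\|P\|_\infty$ and $\kappa(P')\geq e^{-N}\|P'\|_\infty$. If $Z(P)$ and $Z(P')$ are isotopic, then $P$ is joined to $P'$ or to $-P'$ by a regular path in $V_d$, for every $d\geq CN\ln N$ of the same parity as $m$. The path can be chosen to induce any given bijection between the two sets of ovals that respects nesting.
\end{thm}

\begin{cor}[Number of typical chambers]\label{cor count}
Let $\beta\in(0,1)$. The least number of chambers whose union has measure at least $\beta$ is $\exp((h+o(1))d)$.
\end{cor}

\begin{cor}[Monodromy and contraction of ovals]\label{cor monodromy}
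The set $\Omega_d$ can be chosen so that the following holds for each of its curves. Every permutation of the ovals that respects nesting is induced by a loop in the chamber. Moreover, all the empty ovals can be contracted simultaneously to points along a path that stays in the chamber until its endpoint.
\end{cor}

\begin{rems}\leavevmode
\begin{itemize}
\item We do not claim that the logarithms in Theorems~\ref{thm main} and~\ref{thm stable} are necessary. We treat only the projective plane.
\item The constant $h$ is the entropy of the nesting pattern of the Bargmann--Fock field per area $2\pi$, see~\eqref{eq rate}. We do not know its value.
\item Every chamber of degree $m$ contains a form with integer coefficients of bit size $m^{O(m^2)}$ \cite{BPR}. Its discriminant is a non-zero integer, so Theorem~\ref{thm stable} applies to it with $N=m^{O(m^2)}$. Thus any two isotopic curves of degree $m$ are joined by a regular path in degree $m^{O(m^2)}$, up to sign.
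\end{itemize}
\end{rems}

\paragraph*{Related works.}
The variance asymptotics of \cite{Let} were completed in \cite{LP} and extended to all cumulants in \cite{AGLS}. On the topological side, Gayet and Welschinger proved that curves with a nearly maximal number of ovals are exponentially rare \cite{GW11}, and that the expected number of ovals has order $d$ \cite{GW14,GW16}. Nazarov and Sodin proved a law of large numbers for the number of components of a Gaussian nodal set \cite{NS16}, and Sarnak and Wigman obtained limiting frequencies for nesting patterns \cite{SW}. These frequencies determine neither the isotopy class nor its probability.

Two earlier works are closest to Theorems~\ref{thm main} and~\ref{thm stable}. Diatta and Lerario \cite{DL} showed that a random hypersurface can be deformed, without crossing the real discriminant, to one of much lower degree; see \cite{Anc} for general varieties. We use their argument in Section~\ref{sec main}. It does not compare two curves with the same topology. Nabutovsky \cite{Nab91} proved that two isotopic compact curves of degree $m$ in $\R^2$ are connected through algebraic curves of degree at most $\exp(m^{O(m^2)})$. The last remark above removes one exponential from this bound. He also proved that there is no recursive bound of this kind for hypersurfaces of high dimension \cite{Nab89}.

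Theorem~\ref{thm entropy} uses the percolation estimates for nodal lines that originate in the work of Beffara and Gayet \cite{BG}. Its proof borrows from Nazarov and Sodin the stability of nodal sets \cite{NS16} and the use of almost singular zeros as independent switches \cite{NS20}.

\paragraph*{About the proof.}
To prove Theorem~\ref{thm stable}, we sweep $\R\P^2$ by a growing disc. Outside the disc we keep the given curve, and inside we replace it by straight chords. This deforms the curve to a line or to the empty curve, and the only accidents are the disappearances of empty ovals. Although the curve may have exponentially small features, a suitable reparametrization makes the whole deformation almost analytic, so that it can be approximated in degree $O(N\ln N)$. We then keep each oval alive at an infinitesimal size instead of letting it disappear. Carrying $n$ such ovals costs only $O(\sqrt n)$ in degree. The resulting curve depends only on the nesting pattern, up to rigid isotopy.

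The difficulty in Theorem~\ref{thm entropy} is that the isotopy class forgets where the ovals are. We show that their approximate positions can be recovered from it with little extra information, because large nodal domains are rare. The isotopy class then carries almost the same information as a family of independent local patterns. The positivity of $h$ requires a separate argument.

\paragraph*{Outline of the paper.}
Section~\ref{sec setting} contains our conventions and some Gaussian estimates. Theorems~\ref{thm stable}, \ref{thm main} and~\ref{thm entropy} are proved in Sections~\ref{sec stable}, \ref{sec main} and~\ref{sec entropy} respectively, and the corollaries in Section~\ref{sec cor}.

\section{Random real plane curves}\label{sec setting}

\subsection{General setting}\label{subsec setting}

The letters $c$ and $C$ denote positive constants that may change from line to line. For $d\geq3$, the forms of $V_d$ with a non-real singular point have codimension at least $2$, since a pair of conjugate singular points depends on four real parameters and imposes six conditions. Hence two nonsingular curves $P,P'\in V_d$ are rigidly isotopic if and only if a regular path in $V_d$ joins $P$ to $\pm P'$.

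The real locus of a regular form consists of ovals and, in odd degree, of one non-contractible component. Its \emph{nesting tree} has a root and one further vertex for each oval. The parent of an oval is the innermost oval that surrounds it, or the root if there is none. For a given parity of the degree, this unlabelled rooted tree is a complete isotopy invariant.

The \emph{regions} of $P$ are the components of $\R\P^2\setminus Z(P)$. They correspond to the vertices of the tree, an oval corresponding to the region just inside it. An empty oval has \emph{height} $1$, and the height of any other oval is one more than the largest height of its children.

\subsection{Estimates for the Gaussian field}\label{subsec Gaussian}

Here and in Section~\ref{sec entropy}, lengths on $\S^2$ and $\R\P^2$ are multiplied by $\sqrt d$, so that $\R\P^2$ has area $2\pi d$. The field $f=f_d$ has covariance $\langle x,x'\rangle^d$ and is invariant under rotations. In the chart $y\mapsto[y_1:y_2:\sqrt d]$, after relabelling the coefficients by $\alpha\in\mathbb N^2$, it reads
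\begin{equation}\label{eq chart}
f(y)=\Big(1+\frac{|y|^2}d\Big)^{-\frac d2}\sum_\alpha a_\alpha w_\alpha\frac{y^\alpha}{\sqrt{\alpha!}},
\qquad w_\alpha^2=\prod_{0\leq i<|\alpha|}\Big(1-\frac id\Big).
\end{equation}
Its limit is the Bargmann--Fock field
\[
F(y)=e^{-|y|^2/2}\sum_\alpha a_\alpha\frac{y^\alpha}{\sqrt{\alpha!}},
\]
which is stationary with covariance $e^{-|y-y'|^2/2}$. We use the following one-arm estimate, see \cite{BG} and, for this form, \cite[Sect.~1.2]{MV}.

\begin{thm}\label{thm arm}
There exist $C,\nu>0$ such that, for $1\leq r\leq R$, the set $\{F\geq0\}$ connects the two boundary circles of the annulus $\{r\leq|y|\leq R\}$ with probability at most $C(r/R)^\nu$.
\end{thm}

The same holds for $\{F\leq0\}$. If neither set crosses the annulus, then the annulus contains circuits of both signs, hence an oval of $F$ surrounding the inner disc.

\begin{lem}\label{lem Gaussian}
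Let $u$ be $F$, or $f_d$ with $d$ large, and let $B$ be a ball of radius $2$. The following bounds are uniform in $d$ and $B$.
\begin{enumerate}
\item $\P(\kappa(u_{|B})\leq\epsilon)\leq C\sqrt\epsilon$. The same holds for the restriction of $u$ to a unit segment.
\item The number of regions that meet $B$ has bounded moments of every order.
\item After decreasing $\nu$, the probability that $B$ meets a region of diameter at least $R$ is at most $CR^{-\nu}$.
\end{enumerate}
\end{lem}

\begin{proof}
1. The derivatives of $u$ have bounded variances, so its $\mathcal C^2$ norm on a ball of fixed radius has Gaussian tails. Suppose that this norm is at most $\epsilon^{-1/4}$ and that $\kappa(u_{|B})\leq\epsilon$. Then $|u|+|\nabla u|\leq2\epsilon$ on a subset of $B$ of area at least $c\epsilon^{5/2}$. The expected area of this set is $O(\epsilon^3)$, and Markov's inequality gives the bound. On a segment the two exponents are $5/4$ and $2$.

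2. Let $\epsilon$ be the smaller of $1$ and the value of $\kappa$ on the concentric ball $B'$ of radius $3$. Following the gradient of $|u|$ for a length at most $1$, we see that each region meeting $B$ contains a point of $B'$ where $|u|\geq\epsilon/2$.

Let $p$ be the power series in the expression of $u$, so that $|u|\leq|p|$. Since $\E|p(z)|^2\leq e^{|z|^2}$ on $\C^2$, the supremum $M$ of $|p|$ on a fixed large complex ball has bounded expectation. The Taylor polynomial $p_k$ of degree $k=\lceil C\ln(2+M/\epsilon)\rceil$ is within $\epsilon/8$ of $p$ on $B'$. Each region meeting $B$ therefore contains a component of $B'\cap\{|p_k|>\epsilon/4\}$. There are $O(k^2)$ such components by the Thom--Milnor bound \cite{BCR}, and $k$ has exponential tails.

3. We have $0\leq1-w_\alpha\leq|\alpha|^2/d$. Hence $f-F$ and its derivatives of order at most $2$ have variances $O((1+|y|)^Cd^{-2})$ for $|y|\leq d^{1/4}$. By the Sobolev inequality and the first point, there is $c>0$ such that, outside an event of probability $O(d^{-c})$, we have $|f-F|\leq d^{-1/2}$ and $\kappa(F)\geq d^{-1/4}$ on the ball of radius $d^c$.

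On this event, the gradient flow of $F$ pushes a path in $\{f>0\}$ to a path in $\{F>0\}$ while moving it by at most $1$. The same holds for the other sign. Theorem~\ref{thm arm} gives the bound for $R\leq d^c$. Larger values of $R$ follow by monotonicity, since all diameters are $O(\sqrt d)$.
\end{proof}

\section{Proof of Theorem~\ref{thm stable}}\label{sec stable}

\subsection{Ovals of infinitesimal size}

A singular zero of a form is \emph{solitary} if the Hessian is definite there. Let $K\in V_D$ have only solitary singular zeros. An \emph{opening} of $K$ is a form of $V_D$, close to $K$, whose value at each solitary zero has the sign opposite to that of the Hessian. Near such a point an opening is strictly convex or strictly concave. It is therefore regular, and its curve has one small empty oval in place of each solitary zero. The openings of $K$ form a convex set.

Suppose that $K_s$ is a path of such forms, each admitting openings, along which the solitary zeros move continuously and their number is constant. An opening of $K_s$ is then an opening of $K_{s'}$ for $s'$ near $s$. By compactness, \emph{a regular path joins the openings of $K_0$ to those of $K_1$}.

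A \emph{point form} for a finite set $X\subset\R\P^2$ is a form $T\geq0$ of even degree whose zero set is $X$ and all of whose zeros are solitary. The point forms of a given degree for $X$ form a convex set. The form $c_p(x)=1-\langle x,p\rangle^2$ is a point form for $\{p\}$. If $A$ is regular and does not vanish on $X$, then $A(T-\epsilon)$ is an opening of $AT$ for small $\epsilon>0$.

We fix a countable dense set $\mathcal P\subset\R\P^2$ of points whose affine coordinates are jointly algebraically independent over $\mathbb Q$. We set $b(n)=2\lceil\sqrt{2n}\,\rceil+4$.

\begin{lem}\label{lem point form}
Every set $X$ of at most $n$ points of $\mathcal P$ has a point form $T_X$ of degree $b(n)-2$.
\end{lem}

\begin{proof}
Let $k=\lceil\sqrt{2n}\,\rceil$. Since $\dim V_k\geq n$ and the points are generic, there are forms $\ell_p\in V_k$ that vanish on $X\setminus\{p\}$ but not at $p$. Let $(g_i)$ be a basis of the forms of $V_k$ vanishing on $X$, and set
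\[
T_X=\sum_ig_i^2+\sum_{p\in X}\ell_p^2\,c_p .
\]
This form has a solitary zero at each point of $X$. It has no other zero, because the $g_i$ and the $\ell_p$ span $V_k$.
\end{proof}

\begin{lem}\label{lem transport}
Let $(A_t)_{0\leq t\leq1}$ be a regular path in $V_D$. Let $X_0,X_1\subset\mathcal P$ be sets of at most $n$ points, disjoint from $Z(A_0)$ and $Z(A_1)$ respectively. Suppose that a bijection $X_0\to X_1$ matches points lying in regions that correspond along the path. Then the openings of $A_0T_{X_0}$ and $A_1T_{X_1}$ are joined by a regular path in $V_{D+b(n)}$ that follows the ovals of $A_t$ and induces this bijection on the small ovals.
\end{lem}

\begin{proof}
With $A_t$ fixed, we can move one point $p$ of the current set $X$ to any unoccupied point $p'\in\mathcal P$ of the same region. To do so, join $T_X$ to $T_{X\setminus\{p\}}c_p$ by a segment, move $p$ to $p'$ inside the region while avoiding the other points, and finish with another segment.

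With $X$ fixed, we can let $t$ vary as long as $Z(A_t)$ avoids $X$. By compactness, $[0,1]$ splits into finitely many intervals during each of which every region contains a fixed non-empty open set. Alternating the two operations leads from $A_0T_{X_0}$ to $A_1T_{X_1}$, and we pass to openings.
\end{proof}

\begin{dfn}
A path of forms $(A_t)$ has a \emph{death} at time $t_0$ if $A_{t_0}$ has exactly one singular zero $p$, this zero is solitary, $A_t$ is an opening of $A_{t_0}$ just before $t_0$, and $A_t$ has no zero near $p$ just after $t_0$. An \emph{extinction} of $P$ is a path from $P$ to $\pm1$ or to a non-zero linear form that is regular except for finitely many deaths.
\end{dfn}

\begin{prop}\label{prop normal form}
Let $P$ and $P'$ be regular forms that admit extinctions in $V_D$, and let $\varphi$ be an isomorphism between their nesting trees. Let $n_j$ be the number of ovals of height $j$. Then $P$ is joined to $\pm P'$ by a regular path that induces $\varphi$ and has degree $D+\sum_{j:\,n_j>0}b(n_j)$.
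\end{prop}

\begin{proof}
We label ovals, and assign them heights, according to the initial curve $Z(P)$. Suppose that we have a path $(A_t)$ starting at $P$ along which exactly the ovals of height at most $j$ die. We construct a path, with degree larger by $b(n_j)$, along which exactly the ovals of height less than $j$ die.

The new path consists of openings of $A_tT_X$, where $X\subset\mathcal P$ has one point for each oval of height $j$ that has already died. This point lies in the region of the parent of that oval, and the parent does not die. Between deaths we apply Lemma~\ref{lem transport}. Across the death of an oval of smaller height, we keep $X$ fixed and follow $A_t(T_X-\epsilon)$.

Suppose now that an oval of height $j$ dies at the point $p$ at time $t_0$. Let $t_1>t_0$ be close to $t_0$, and set
\[
K_s=(1-s)A_{t_0}+sA_{t_1}c_p,\qquad0\leq s\leq1 .
\]
On a fixed small disc around $p$, the forms $A_{t_0}$ and $A_{t_1}c_p$ have the same sign and vanish only at $p$, where they have solitary zeros. Outside this disc, $K_s$ is $\mathcal C^1$-close to $A_{t_0}(1-s+sc_p)$, hence regular. Thus the singular zeros of $K_sT_X$ are the solitary zeros $X\cup\{p\}$. This form has the openings $K_sT_X-\epsilon(K_s+eT_X)$, where $e$ is a constant or linear form with the sign of the Hessian of $K_s$ at $p$.

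Just before $t_0$, our path consists of openings of $K_0T_X$. We continue it to an opening of $A_{t_1}c_pT_X$, move $p$ to a nearby point of $\mathcal P$, and add this point to $X$. This completes the construction.

Let $J$ be the largest height. Starting from the extinction, we apply the construction for $j=J,\dots,1$. We obtain a regular path from $P$ to a form $B_0$, where $B_J$ is constant or linear and $B_{j-1}$ is an opening of $B_jT_{X_j}$. In the same way, $P'$ yields forms $B'_j$. The forms $B_J$ and $\pm B'_J$ are joined by a regular path. If $B_j$ is joined to $\pm B'_j$ by a regular path inducing $\varphi$, then so are $B_{j-1}$ and $\pm B'_{j-1}$ by Lemma~\ref{lem transport}, at the cost of $b(n_j)$ in degree. The result follows by descending induction on $j$.
\end{proof}

\subsection{Counting nests}

We use a consequence of Arnold's inequalities (see \cite{Arn} and \cite[Sect.~3]{Vir}): a nonsingular curve of degree $2l$ has at most $(l-1)(l-2)+1$ non-empty ovals. We combine it with a polynomial ham sandwich argument.

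\begin{lem}\label{lem nests}
A regular form $P\in V_m$ has at most $Cm^2/j^2$ ovals of height $j$. Consequently, $\sum_{j:\,n_j>0}b(n_j)\leq Cm\ln m$.
\end{lem}

\begin{proof}
After a perturbation, $P$ is irreducible. Assume that $n=n_j>0$ and let $l=\lceil\sqrt{2n}\,\rceil$. The curve contains $n$ nests of $j$ ovals with disjoint interiors, so $nj\leq m^2$ by Harnack's inequality. This proves the bound if $j<4$. It also does so if $2l\geq m$, since $j$ is then bounded.

Otherwise, choose in each nest four disjoint blocks of $\lfloor j/4\rfloor$ consecutive ovals. With each block associate the odd continuous function
\[
Q\longmapsto\sum_{O\text{ in the block}}\Big(\max\big(0,\min_OQ\big)+\min\big(0,\max_OQ\big)\Big)
\]
on $V_{2l}$. Since $\dim V_{2l}>4n$, the Borsuk--Ulam theorem gives $Q\neq0$ at which all these functions vanish. In each block, either $Z(Q)$ meets every oval, or $Q$ is positive on one oval and negative on another.

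A block of the second kind gives an oval of any nonsingular small perturbation of $Q$, lying between these two ovals and surrounding the inner one. In each nest, all the ovals so obtained, except possibly one, are non-empty. Hence there are at most $(l-1)(l-2)+1+n\leq3n$ blocks of the second kind, and at least $n$ of the first kind. As $2l<m$, B\'ezout's theorem gives $n\lfloor j/4\rfloor\leq2lm$, which is the required bound.
\end{proof}

\subsection{Construction of an extinction}

\begin{prop}\label{prop extinction}
Let $N\geq m\geq2$ and let $P\in V_m\setminus\{0\}$ satisfy $\kappa(P)\geq e^{-N}\|P\|_\infty$. Then $P$ has an extinction of degree $O(N\ln N)$.
\end{prop}

We may assume that $m\geq7$, that $N$ is large and that $\|P\|_\infty=1$. Let $\delta=e^{-N}$. We call a quantity \emph{moderate} if its absolute value is at most $\delta^{-C}$, and \emph{appreciable} if it is at least $\delta^C$, for an absolute constant $C$. Thus $C^m$ is moderate, and so are the derivatives of bounded order of a moderate polynomial of degree $O(m)$. Each small parameter chosen below is a fixed power of $\delta$.

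We will use two general facts. The first one follows by writing $u=(uv)/v$ where $v$ is appreciable, and symmetrically:
\begin{equation}\label{eq product}
\begin{gathered}
\text{if $u,v$ have moderate $\mathcal C^1$ norms, and $\kappa(u)$, $\kappa(v)$, $\inf(|u|+|v|)$}\\
\text{are appreciable, then $\kappa(uv)$ is appreciable.}
\end{gathered}
\end{equation}
The second is the \L ojasiewicz inequality \cite{BCR}: if $u$ and $v$ are continuous semialgebraic functions on a compact semialgebraic set and $u^{-1}(0)\subset v^{-1}(0)$, then $|u|\geq c|v|^C$. We apply it only to families that do not depend on $m$ or $N$.

\subsubsection{General position}

Let $u(x,\theta)=P(\sin x\cos\theta,\sin x\sin\theta,\cos x)$ for $0\leq x\leq\pi/2$. The \emph{slice} $p_s=u(s,\cdot)$ is a trigonometric polynomial of degree at most $m$. A \emph{fold} is a point where $u=u_\theta=0$.

\begin{lem}\label{lem generic}
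After moving $P$ along a regular segment, there is an appreciable $\delta_0$ such that:
\begin{enumerate}
\item $|u|+|u_\theta|+|u_x|\geq\delta_0$ and $|u|+|u_\theta|+|u_{\theta\theta}|\geq\delta_0$;
\item $|u|+|u_\theta|\geq\delta_0\min(1,\dist(\cdot,\text{folds}))$;
\item the numbers $0$, $\pi/2$ and the first coordinates of the folds differ pairwise by at least $\delta_0$.
\end{enumerate}
\end{lem}

\begin{proof}
Add to $P$ a uniform random element of the $\mathcal C^1$ ball of radius $\delta/10$ in $V_6$ or $V_7$, according to parity. We consider four evaluations in turn: $u$ at the pole; $(u,u_\theta)$ at a point of the equator; $(u,u_\theta,u_{\theta\theta})$ at a point other than the pole; and $(u,u_\theta)$ at two distinct points of a parallel with $0<x<\pi/2$. Each depends on $k\leq3$ parameters and maps the space of perturbations onto $\R^{k+1}$. By the \L ojasiewicz inequality, its least singular value is appreciable when the parameters stay at an appreciable distance from the excluded positions.

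For such parameters, the evaluation has norm at most $2\epsilon$ with probability at most a moderate multiple of $\epsilon^{k+1}$. To control all of them, it suffices to test a net whose size is a moderate multiple of $\epsilon^{-k}$. Hence each evaluation is appreciable on the whole of such a parameter set with probability at least $9/10$.

The first two evaluations make $|u|+|u_\theta|$ appreciable within an appreciable distance of the pole and of the equator. The third one and the bound on $\kappa(P)$ then give point 1. Therefore $(u,u_\theta)$ has an appreciable Jacobian wherever it is smaller than a suitable power of $\delta$. The inverse function theorem gives point 2, and shows that the folds are at appreciable distances from one another. The fourth evaluation now gives point 3.
\end{proof}

\subsubsection{Straight caps}

A \emph{cap} for a trigonometric polynomial $p$ is a moderate polynomial $E$ of degree at most $m+1$ on the closed unit disc $\D$ such that $E(e^{i\theta})=p(\theta)$. Suppose that $p$ has degree at most $m$ and simple real zeros, and that these zeros are paired by disjoint chords of $\D$. Let $\ell_j$ be an affine function with unit gradient vanishing on the $j$-th chord, and let $L=\prod\ell_j$. On the circle, $g=p/L$ is a trigonometric polynomial without real zeros. We extend $g$ harmonically to $\D$ and call $gL$ the \emph{straight cap} of $p$ for this pairing.

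\begin{lem}\label{lem straight}
If $p$ is moderate and $\kappa(p)$ is appreciable, then $gL$ is moderate and $\kappa(gL)$ is appreciable.
\end{lem}

\begin{proof}
The Mahler measure is multiplicative, and is at least $1/2$ for each $\ell_j$. Hence $g$ is moderate. At a minimum of $|g|$ on the circle we have $g'=0$, so $\kappa(p)$ is at most a moderate multiple of $\min|g|$. By the maximum principle, $g$ is appreciable on $\D$. It remains to bound $\kappa(L)$.

The function $L_j=L/\ell_j$ is appreciable at both ends of the $j$-th chord, because $p'$ is. It is then appreciable along this chord, on which $\ln|L_j|$ is concave. A point of $\D$ where $|\ell_j|\leq r$ lies within $O(\sqrt r)$ of the chord. Hence, for some appreciable $r$, both $L_j$ and $|\nabla L|$ are appreciable on $\{|\ell_j|\leq r\}$.

The rest of $\D$ is a union of convex sets on which $\ln|L|$ is concave. Moreover $\ln|L|$ is concave in $\theta$ along their circular sides, where $L$ is a product of sines. The minimum of $|L|$ on such a set is thus attained where some $|\ell_j|$ equals $r$, so it is appreciable.
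\end{proof}

We let $s$ increase from $0$ to $\pi/2$, starting with the empty pairing. As long as $s$ stays at an appreciable distance from the folds, we use the straight cap of $p_s$, and the pairing is carried along by continuity.

\subsubsection{Crossing a fold}\label{subsubsec fold}

Let $(s_0,\theta_*)$ be a fold, and let $\gamma$ be a small parameter, to be fixed below. For $|s-s_0|\leq\gamma$, Rouch\'e's theorem shows that $p_s$ has exactly two complex zeros near $\theta_*$, within a moderate multiple of $\sqrt\gamma$ of it. They are the zeros of the restriction to the circle of
\[
w(z)=c_0-\re(ze^{-i\theta_0}),
\]
where $c_0$ and $\theta_0$ are real and depend smoothly on $s$. The two zeros are real and distinct when $c_0<1$. The number $c_0-1$ changes sign at $s_0$, and it is appreciable at $s_0\pm\gamma$ because $\kappa(p_s)$ is. At the other real zeros, $p_s'$ is appreciable. There are three cases.
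\begin{itemize}
\item[(A)] The two zeros become real at $s_0$. We pair them together and set $\ell=1$.
\item[(B)] They cease to be real, and were paired together. We set $\ell=1$.
\item[(C)] They cease to be real, and were paired with two other zeros $a,a'$. We pair $a$ with $a'$ after the fold. We let $\ell$ be the affine function with unit gradient that vanishes on this new chord and is positive at $e^{i\theta_0}$.
\end{itemize}
Let $\Delta$ be the triangle with vertices $a,a',e^{i\theta_0}$ in case (C), and the point $e^{i\theta_0}$ otherwise. Let $L$ be the product associated with the remaining chords, which avoid $\Delta$. We write $p_s=gL\ell w$ on the circle and extend $g$ harmonically.

We claim that $g$ and $\kappa(L)$ are appreciable, and that $L$ is appreciable on an appreciable neighbourhood of $\Delta$, with bounds that do not depend on $\gamma$. For $\kappa(L)$, the proof of Lemma~\ref{lem straight} applies. The function $L$ is appreciable at $a$ and $a'$ because $p_s'$ is, and at $e^{i\theta_0}$ because $p_s''$ is. Concavity extends this bound to $\Delta$. Finally, if $\min|g|=\epsilon$ is very small, then Lemma~\ref{lem generic} places the minimum within a moderate multiple of $\epsilon$ of $\theta_*$. There $p_s''$ is at most a moderate multiple of $\epsilon+\sqrt\gamma$. Since $p_s''$ is appreciable near $\theta_*$, so is $\epsilon$.

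We use the caps
\[
E_\lambda=gLq_\lambda,\qquad q_\lambda=\ell w-\lambda(1-|z|^2),
\]
and we want their radial derivative to have the sign of $u_x$ at the fold. Since $u(s,\theta_0)=gL\ell\,(c_0-1)$, this is the sign of $-gL$ in case (A), and that of $gL$ in cases (B) and (C). When $c_0=1$, the radial derivative of $q_\lambda$ at $e^{i\theta_0}$ is $2(\lambda-\lambda_*)$, where $\lambda_*=\ell(e^{i\theta_0})/2$.

In case (A), we use $E_0$ for $|s-s_0|\leq\gamma$. In cases (B) and (C), we take a small $\eta>0$ and proceed in three steps.
\begin{enumerate}
\item At $s=s_0-\gamma$, the straight cap is $E_{\lambda_0}$ for some $\lambda_0$, and we increase $\lambda$ from $\lambda_0$ to $\lambda_*+\eta$. In case (B), $\lambda_0=0$, and the $q_\lambda$ define a line or circles through two real points. In case (C), they define the conics through four real points of the circle. The only one that is singular in $\D$ is the pair of diagonals. Its parameter is less than $\lambda_0$, because $q_0>0>q_{\lambda_0}$ inside the quadrilateral. Moreover $\lambda_0\to\lambda_*$ as $c_0\to1$. In both cases we meet no singular zero in $\D$.
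\item We keep $\lambda=\lambda_*+\eta$ and let $s$ increase to $s_0+\gamma$. For $c_0=1$, the only possible singular members of the pencil are $q_0$ and $q_{\lambda_*}$. Hence we meet no singular zero if $\gamma$ is small in terms of $\eta$, and the radial derivative has the required sign.
\item At $s=s_0+\gamma$, we decrease $\lambda$ to $0$. In case (C), two base points of the pencil are now non-real. Its only real singular member is $\ell w$, which has no singular zero in $\D$. In case (B), the function $q_\lambda$ has its minimum $c_0-\lambda-1/(4\lambda)$ at the point $e^{i\theta_0}/(2\lambda)$. Hence a circle shrinks to a point and disappears at $\lambda=\frac12(c_0+\sqrt{c_0^2-1})$, at an appreciable distance from $\partial\D$. This is the only singular zero that occurs in $\D$.
\end{enumerate}
At the end of the interval where $c_0>1$, we join $E_0$ to the straight cap by a segment. The two caps differ only by their non-vanishing factors.

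When $c_0=1$ and $0\leq\lambda\leq\lambda_*$, the zeros of $q_\lambda$ in $\D$ lie in $\Delta$. Indeed, $q_{\lambda_*}$ defines the two sides of $\Delta$ through $e^{i\theta_0}$, or this point alone, and it has the same sign as $q_0$ on $\D\setminus\Delta$.

The family $q_\lambda$ has a bounded number of parameters, and the vertices of $\Delta$ are at appreciable distances from one another. The \L ojasiewicz inequality therefore makes all the preceding statements quantitative. Choosing first $\eta$ and then $\gamma$, we obtain that $q_\lambda$ is appreciable outside the neighbourhood of $\Delta$ on which $L$ is appreciable. Together with~\eqref{eq product}, this gives the following properties.
\begin{itemize}
\item Along the path, $|E|+|\nabla E|$ is appreciable, except near the place and time at which the circle of case (B) disappears. Near this event, $\partial_\lambda E$ is appreciable and the Hessian of $E$ is definite with appreciable eigenvalues.
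\item While $s$ crosses $[s_0-\gamma,s_0+\gamma]$, the radial derivative of $E$ has the sign of $u_x(s_0,\theta_*)$ on an appreciable neighbourhood of $e^{i\theta_*}$.
\end{itemize}

\subsubsection{Gluing the cap to the curve}

We use a classical almost analytic cut-off function, see \cite[Sect.~1.3]{Hor}. Convolving a step function with the uniform densities on intervals of lengths $1/(20j\ln N)$, for $1\leq j\leq N+1$, gives a non-increasing function $\chi$ such that
\begin{equation}\label{eq cutoff}
\chi=1\text{ on }(-\infty,1],\quad\chi=0\text{ on }[1.1,+\infty),\quad|\chi^{(j)}|\leq j!\,(40\ln N)^j\text{ for }j\leq N .
\end{equation}
Let $\rho$ and $\sigma$ be the functions on $[0,\pi/2]$ that increase from $0$ to $1$ and whose derivatives are proportional to $\chi(x)\cos x$ and to $1-\chi(x-0.2)$ respectively. Then $\rho$ is concave and $\sigma$ is convex, so that
\begin{equation}\label{eq convex}
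\rho'\geq(1-\rho)/2\qquad\text{and}\qquad\sigma'\geq\sigma/2 .
\end{equation}
Given a cap $E$ for $p_s$, we define a function on the upper hemisphere by
\begin{equation}\label{eq glue}
G(x,\theta)=\begin{cases}
E\big(\rho(x)e^{i\theta}\big)&\text{if }x\leq1.2,\\
u\big(s+(\frac\pi2-s)\sigma(x),\theta\big)&\text{if }x\geq1.1 .
\end{cases}
\end{equation}
Both expressions equal $p_s(\theta)$ on the overlap. We extend $G$ to $\S^2$ with the parity of $m$. It is of class $\mathcal C^N$, since $\rho$ is proportional to $\sin x$ near the pole and $\sigma$ is affine near the equator.

For $x\leq1$, the function $G$ inherits the bounds of $E$. Consider a point with $x\geq1$, away from the deaths, where $|G|+|\nabla G|\leq\epsilon$ for a sufficiently small $\epsilon$. At the corresponding point, the radial derivative of $E$, or the derivative $u_x$, is appreciable. Hence $\rho'$, or $(\frac\pi2-s)\sigma'$, is at most a moderate multiple of $\epsilon$. By~\eqref{eq convex}, the argument of $E$, or of $u$, lies within a moderate multiple of $\epsilon$ of the gluing circle. Thus $|p_s(\theta)|+|p_s'(\theta)|$ is at most a moderate multiple of $\epsilon$. It follows that, away from the deaths, $|G|+|\nabla G|$ is appreciable whenever $\kappa(p_s)$ is.

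While $s$ crosses $[s_0-\gamma,s_0+\gamma]$, the same argument shows that, at such a point, the argument of $E$ or $u$ is close to the fold. Hence $\partial_xG$ is zero or has the sign of $u_x(s_0,\theta_*)$ there. Let
\[
R=\pm X_3\ \text{ if $m$ is odd},\qquad R=\pm X_3(X_1\cos\theta_*+X_2\sin\theta_*)\ \text{ if $m$ is even}.
\]
We choose the sign so that $\partial_xR$ has the sign of $u_x(s_0,\theta_*)$ for $\theta$ near $\theta_*$ and $1\leq x\leq\pi/2$. On this set $|\partial_xR|\geq c$, so that $\kappa(G+\epsilon R/100)\geq c\epsilon$. We choose $\epsilon$ after $\gamma$, switch this correction on just before $s$ crosses the interval, and switch it off just after.

For $s=0$, the cap is constant and $G=u(\frac\pi2\sigma(x),\theta)$. We join $P$ to this function through the functions $u(\beta(x),\theta)$, where $\beta=(1-t)x+t\frac\pi2\sigma(x)$. Where such a function is very small, $\beta$ is appreciable, and so is $\beta'\geq\beta/2$. Hence $\kappa$ stays appreciable along this path too.

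\subsubsection{Removing the zeros on the equator}

When $s=\pi/2$, the function $G$ depends only on the cap. Its boundary value $p$ satisfies $p(\theta+\pi)=(-1)^mp(\theta)$, and $G=p$ for $x\geq1.1$. We now let $p$ vary among trigonometric polynomials with this symmetry, and keep the same definition of $G$.

Write $p=g\prod_{i=1}^{2k}\sin\frac{\theta-\theta_i}2$. Deform $g$ linearly to $\pm1$, and then move the $\theta_i$ linearly to equally spaced positions, using straight caps throughout. During the second motion, $\ln|p'(\theta_i)|$ is a concave function of time, so $p'(\theta_i)$ stays appreciable. Since $\ln|p|$ is concave between consecutive zeros, $\kappa(p)$ stays appreciable as well.

If $k\geq2$, some chord joins two consecutive zeros. Bring these zeros together at their midpoint $\theta_*$ and make them non-real, doing the same to the antipodal pair. At $\theta_*$ we use the factor $w$ of case (A), in reverse. At $\theta_*+\pi$ we use the factor $q_\lambda$ of case (B) or (C). The factor $w$ is appreciable near the corresponding set $\Delta$, so the estimates of Section~\ref{subsubsec fold} apply.

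At the crossing, the radial derivative of the cap has the sign of $-p''$ at $\theta_*$ and that of $p''$ at $\theta_*+\pi$. These signs differ by the factor $(-1)^{m+1}$, as do the signs of $\partial_xR$ on the two meridians. Hence the same correction $R$ works at both points.

This lowers $k$ by $2$, and we repeat the procedure. The constants do not accumulate, because each round starts from equally spaced zeros. We end with $G=\pm1$, or with $G$ proportional to $\rho(x)\sin(\theta-\theta_1)$. In the latter case, we deform $\rho(x)$ linearly to $\sin x$ and reach a linear form.

\subsubsection{Polynomial approximation}

We have built a path of functions $G_t$, continuous in $\mathcal C^2(\S^2)$, from $P$ to a constant or linear form. Away from the deaths, $|G_t|+|\nabla G_t|$ is appreciable. Each death occurs where $\rho'$ is appreciable. On an appreciable neighbourhood of it, in space and time, $\partial_\lambda G$ is therefore appreciable and the Hessian of $G$ is definite with appreciable eigenvalues.

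Each $G_t$ can be written as
\[
\re\sum_{k=0}^{m+1}g_k(X_3)(X_1+iX_2)^k .
\]
We claim that $\|g_k^{(N)}\|_\infty\leq N!\,(C\ln N)^N$ on $[-1,1]$. Near the poles, $g_k$ is holomorphic and moderate on a fixed complex neighbourhood. At any other point, we may replace $\rho$ and $\sigma$ by their Taylor polynomials of degree $N$ without changing $g_k^{(N)}$. By~\eqref{eq cutoff}, these polynomials are bounded on a complex disc of radius $c/\ln N$. As $E$ and $u$ have degree $O(N)$, the modified $g_k$ is moderate on such a disc. Cauchy's estimate gives the claim, the moderate factor being absorbed in $C^N$.

Jackson's theorem \cite[Chap.~4]{Che} states that a function $g\in\mathcal C^n([-1,1])$ is within $(C/D)^n\|g^{(n)}\|_\infty$ of a polynomial of degree $D$, for $D\geq2n$. We apply it to $g_k''$, integrate twice and symmetrize. With $D=\lceil AN\ln N\rceil$, this approximates $G_t$ in $\mathcal C^2(\S^2)$ within $(C/A)^N$, up to a factor polynomial in $D$, by a form of degree $O(D)$ with the parity of $m$. By the choice of the constant $A$, the error is smaller than any prescribed power of $\delta$.

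Take such approximations at sufficiently close times, keeping the two endpoints of the path unchanged, and interpolate linearly. During the third step of case (B), the path is affine in $\lambda$. There we use only the two ends of the step, so that $\partial_\lambda G$ is approximated too. The resulting path of forms is regular away from the deaths. Near each of them, it has a unique critical point, which is a nondegenerate extremum whose value crosses $0$ exactly once and transversally. This path is an extinction of $P$, which proves Proposition~\ref{prop extinction}.

\subsection{Conclusion of the proof}

By Proposition~\ref{prop extinction}, both $P$ and $P'$ have extinctions of degree $O(N\ln N)$. Proposition~\ref{prop normal form} and Lemma~\ref{lem nests} give the required regular path in degree $O(N\ln N+m\ln m)$. It remains a regular path in every larger degree of the same parity. This proves Theorem~\ref{thm stable}.

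\section{Proof of Theorem~\ref{thm main}}\label{sec main}

We follow the truncation argument of \cite{DL}. Let $m$ be the largest integer of the same parity as $d$ such that $Cm\ln m\leq d$, where $C$ is the constant of Theorem~\ref{thm stable}. Then $m$ has order $d/\ln d$. Let $P\in V_m$ be the sum of the spherical harmonic components of $f=f_d$ of degree at most $m$.

We have $\cos^d\phi=\E\cos(S_d\phi)$, where $S_d$ is a simple random walk at time $d$. By Hoeffding's inequality, $t^d$ is therefore within $2e^{-m^2/(2d)}$ of a polynomial of degree $m$ on $[-1,1]$. Hence its Legendre coefficients of index $k>m$ are $O(ke^{-m^2/(2d)})$. These coefficients are the variances of the harmonic components of $f$. Since the $\mathcal C^1$ and $L^2$ norms on $V_d$ are comparable up to a power of $d$, we get
\[
\E\|f-P\|^2_{\mathcal C^1}\leq d^Ce^{-m^2/(2d)} .
\]

Let $\epsilon=e^{-m^2/(8d)}$, and let $\Omega_d$ be the set of nonsingular $f$ such that
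\[
\kappa(f)>\epsilon,\q\quad\sup\big(|f-P|+|\nabla(f-P)|\big)\leq\frac\epsilon2,\qquad\|f\|_\infty\leq\frac1\epsilon .
\]
We apply Markov's inequality, and Lemma~\ref{lem Gaussian} on $O(d)$ balls. The complement of $\Omega_d$ has measure at most $d^C\sqrt\epsilon\leq\exp(-cd/(\ln d)^2)$.

If $f\in\Omega_d$, the segment from $f$ to $P$ is regular and $\kappa(P)\geq\epsilon/2\geq e^{-m}\|P\|_\infty$. Two isotopic curves of $\Omega_d$ thus have isotopic truncations, to which Theorem~\ref{thm stable} applies with $N=m$. By Section~\ref{subsec setting}, the two curves are rigidly isotopic.

\section{Proof of Theorem~\ref{thm entropy}}\label{sec entropy}

\subsection{Information and local patterns}

For a discrete random variable $X$, let $I(X)$ be minus the logarithm of the probability of the value taken by $X$, and let $H(X)=\E I(X)$ be its entropy. Expanding $I(X,Y)$ by the chain rule in both orders gives
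\begin{equation}\label{eq Rokhlin}
\E|I(X)-I(Y)|\leq H(X\mid Y)+H(Y\mid X).
\end{equation}
By prefix coding, a random finite sequence $(k_i)$ of non-negative integers has entropy at most $C\,\E[1+\sum_i\ln(2+k_i)]$. A rooted forest $W$ is encoded by the numbers of children of its vertices, at a cost $O(1+|W|)$, where $|W|$ is its number of vertices.

For a function $u$ on a square $Q$, let $W(u,Q)$ be the unlabelled nesting forest of the ovals of $u$ contained in the interior of $Q$. We take it to be empty if $u$ is not in general position. We set $H_L=H\big(W(F,[0,L]^2)\big)$. By Lemma~\ref{lem Gaussian}, $H_L=O(L^2)$.

Let $u$ be $f_d$ or $F$, and let $Q$ have side $L$. Outside an event of probability $O(L^{-13})$, Lemma~\ref{lem Gaussian} gives $\kappa>L^{-30}$ on $Q$ and on its sides, and we have $|u|>L^{-30}$ at the corners. Thom's isotopy lemma then shows that
\begin{equation}\label{eq stability}
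W(v,Q)=W(u,Q)\qquad\text{whenever }\|v-u\|_{\mathcal C^1(Q)}\leq L^{-50},
\end{equation}
and corresponding ovals of $u$ and $v$ are within distance $1$ of each other.

\subsection{Existence of the limit}

Let $\tau_d$ be the nesting tree of $f_d$, so that $I(\tau_d)=-\ln\mu_d(\mathcal I(f_d))$.

\begin{prop}\label{prop limit}
There exist $C,c_1>0$ such that, for all large $L$,
\[
\limsup_{d\to+\infty}\E\left|\frac{I(\tau_d)}d-\frac{2\pi H_L}{L^2}\right|\leq CL^{-c_1}.
\]
\end{prop}

\begin{proof}
For large $d$, the rescaled plane $\R\P^2$ is almost flat on scales much larger than $L$. Using local grids, we choose rotated copies $Q_1,\dots,Q_M$ of the square $[0,L]^2$ of the chart~\eqref{eq chart}, at mutual distances larger than $2\sqrt L$, that cover all but a fraction $O(L^{-1/2})$ of the area. Let $W_i=W(f,Q_i)$ and $W=(W_1,\dots,W_M)$.

\emph{Comparison of $W$ with independent patterns.} Let $\mathcal W$ be a complex white noise for the uniform probability measure on $\S^5\subset\C^3$, with standard real and imaginary parts. Comparing covariances, we may write
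\[
f(x)=\sqrt{\dim V_d}\;\re\int_{\S^5}\langle x,w\rangle^d\,\mathcal W(dw).
\]
Let $f_i$ be the part of this integral coming from the points whose image in $\C\P^2$ is within rescaled distance $\sqrt L$ of $Q_i$. The fields $f_i$ are independent.

At rescaled distance $t$ from $x$, the integrand and its derivatives of order at most $3$ are $O((1+t)^3e^{-t^2/3})$. The ball of radius $t$ has measure $O(t^4/d^2)$. By the Sobolev inequality, $\E\|f-f_i\|^2_{\mathcal C^1(Q_i)}=O(e^{-L/2})$.

We apply~\eqref{eq stability} to the pairs $(f,f_i)$ and $(F,f)$. For large $d$, we obtain independent variables $W_i^*$ with the law of $W(F,[0,L]^2)$ such that $\P(W_i\neq W_i^*)=O(L^{-13})$. Both $|W_i|$ and $|W_i^*|$ have second moment $O(L^4)$. Encoding one of the two forests on the event that they differ gives $H(W_i\mid W_i^*)+H(W_i^*\mid W_i)=O(1)$. By~\eqref{eq Rokhlin},
\begin{equation}\label{eq independent}
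\E\Big|I(W)-\sum_iI(W_i^*)\Big|=O(M)=O(d/L^2).
\end{equation}

\emph{Comparison of $W$ with $\tau_d$.} Call an oval \emph{large} if it is not contained in the interior of any $Q_i$. Call it \emph{exposed} if its parent is large or is the root. The exposed ovals are thus the large ovals and the roots of the forests $W_i$.

Fix a maximal $1$-separated set $\mathcal N\subset\R\P^2$. For each oval $v$, choose $x(v)\in\mathcal N$ within distance $1$ of $v$, and assign a fixed point of $\mathcal N$ to the root. For each $x\in\mathcal N$, enumerate $\mathcal N$ by increasing distance from $x$. Fix also an ordered representative of every abstract rooted forest, and identify $\tau_d$ and the $W_i$ with their representatives.

We define a code $K$ by listing the exposed ovals in breadth-first order in $\tau_d$. We record the number of children of the root and, for each exposed oval $v$:
\begin{itemize}
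\item whether $v$ is large and, if so, its number of children;
\item the rank of $x(v)$ in the enumeration based at the point of its parent;
\item if $v$ is not large, its index among the roots of its forest $W_i$.
\end{itemize}
The code determines every $x(v)$, hence the square containing each exposed oval that is not large. Therefore $W$ is a function of $(\tau_d,K)$, and $\tau_d$ is a function of $(W,K)$. By~\eqref{eq Rokhlin}, $\E|I(\tau_d)-I(W)|\leq2H(K)$.

For $x\in\mathcal N$, let $N_x$ and $U_x$ be the numbers of regions meeting $B(x,2)$ and $B(x,2L)$ respectively. Let $R_x$ be the largest diameter of a region meeting $B(x,2)$, and let $s_x$ be the distance from $x$ to the complement of the squares.

Let $v$ be an exposed oval and $x=x(v)$. The region of its parent meets $B(x,2)$, and its closure is not contained in the interior of a square. Hence $R_x\geq s_x-1$. The point of the parent is within $R_x+2$ of $x$, so the recorded rank is $O((1+R_x)^2)$. This also holds when the parent is the root: the closure of its region contains a non-contractible loop, hence has the same diameter as $\R\P^2$. The recorded index is at most $U_x$, and the numbers of children add up to the number of exposed ovals. Thus
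\[
H(K)\leq C+C\sum_{x\in\mathcal N}\E\Big[N_x\,\mathbf 1_{R_x\geq s_x-1}\,\ln\big((2+R_x)(2+U_x)\big)\Big].
\]
By H\"older's inequality and Lemma~\ref{lem Gaussian}, each term is $O((1+s_x)^{-\nu/2}\ln L)$. Only a fraction $O(L^{-1/2})$ of the points of $\mathcal N$ have $s_x\leq\sqrt L$. Hence $H(K)=O(dL^{-c})$.

We conclude by~\eqref{eq independent} and the law of large numbers for the $I(W_i^*)$, using that $M/d=2\pi L^{-2}(1+O(L^{-1/2}))$.
\end{proof}

Applying Proposition~\ref{prop limit} to two values of $L$ shows that $2\pi H_L/L^2$ converges to a finite limit $h$, with
\begin{equation}\label{eq rate}
\left|h-\frac{2\pi H_L}{L^2}\right|\leq CL^{-c_1}.
\end{equation}
It also shows that $I(\tau_d)/d\to h$ in $L^1$.

\subsection{Positivity of the limit}

Let $\psi(x)=e^{-|x|^2/2}$. The next lemma says that adding a small multiple of $\psi$ to $F$ can create one empty oval and change nothing else.

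\begin{lem}\label{lem switch}
There exists $\epsilon>0$ such that the following event has positive probability. There is a disc $D\subset B(0,2)$ such that the functions $F_s=F+s\psi$, for $|s|\leq\epsilon$, satisfy:
\begin{enumerate}
\item $\nabla^2F_s\leq-\epsilon$ on $D$, and $F_s\leq-\epsilon$ on $\partial D$;
\item $|F_s(x)|+|\nabla F_s(x)|\geq\epsilon e^{-|x|}$ outside $D$;
\item $\max_DF_{-\epsilon/2}\leq-\epsilon^2$ and $\max_DF_{\epsilon/2}\geq\epsilon^2$.
\end{enumerate}
\end{lem}

\begin{proof}
With positive probability, the power series $\Phi=F/\psi$ has a nondegenerate local maximum at some $y_0\in B(0,1)$. For $x\neq y$, the Gaussian vector $(\Phi(x)-\Phi(y),\nabla\Phi(x),\nabla\Phi(y))$ is nondegenerate. By Bulinskaya's lemma \cite{AW}, distinct critical points of $\Phi$ almost surely have distinct values. Hence $y_0$ is the only singular zero of $F^0=F-\Phi(y_0)\psi$.

By Lemma~\ref{lem Gaussian} and the Borel--Cantelli lemma, $|F|+|\nabla F|\geq e^{-|x|/2}$ for large $|x|$. For a small deterministic $\epsilon$, points 1 and 2 therefore hold with positive probability for all the functions $F^0+s\psi$ with $|s|\leq2\epsilon$, where $D$ is a small disc centred at $y_0$. This event does not depend on the constant coefficient of $\Phi$. It thus occurs together with $|\Phi(y_0)|\leq\epsilon/4$ with positive probability, and then all three points hold.
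\end{proof}

\begin{prop}\label{prop positive}
For every $\theta\in(0,\frac1{10})$, we have $H_L\geq L^{2-4\theta}$ for all large $L$.
\end{prop}

\begin{proof}
Let $Q=[0,L]^2$ and $a=L^\theta$. The \emph{centres} are the points $y\in3a^2\Z^2$ such that $B(y,2a^2)\subset Q$. Their number $k$ has order $L^{2-4\theta}$. The \emph{sites} of a centre $y$ are the points of $(\ln L)\Z^2\cap B(y,a/2)$.

\emph{Independent switches.} The translates $\psi_z$ of $\psi$ to the sites $z$ are unit vectors of the Cameron--Martin space of $F$, and their Gram matrix has norm at most $2$. We may therefore write
\[
F=G+\frac12\sum_z\xi_z\psi_z ,
\]
where the $\xi_z$ are independent standard Gaussian variables, and $G$ is an independent Gaussian field whose covariance operator is at least half that of $F$.

Let $\tilde\psi_z$ be $\psi_z$ multiplied by a smooth cut-off that equals $1$ on $B(z,\frac14\ln L)$ and is supported in $B(z,\frac13\ln L)$. Let $\tilde F=G+\frac12\sum\xi_z\tilde\psi_z$, which is almost surely in general position. Outside an event of probability $O(L^{-13})$, we have $\|F-\tilde F\|_{\mathcal C^2}\leq L^{-100}$, and~\eqref{eq stability} applies to $F$ and $\tilde F$.

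A \emph{switch} at $z$ is an interval $[t_z-\epsilon,t_z+\epsilon]\subset[-A,A]$ with the following property. As $t$ crosses it, $G+\frac t2\tilde\psi_z$ has no singular zero in $B(z,\frac12\ln L)$, except for the birth of one empty oval at $t=t_z$. If $A$ is a large constant, Lemma~\ref{lem switch} shows that a switch exists with probability at least $c$, since the margins in that lemma are much larger than $L^{-100}$ on this ball. Its existence depends only on $G$. We choose the leftmost switch, and call $z$ \emph{free} if $\xi_z$ belongs to it. Each site is free with probability at least $c$.

Call a centre $y$ \emph{active} if it has at least $a$ free sites, and $G$ has an oval in $B(y,a^2)$ that surrounds $B(y,a)$. Let $O_y$ be the innermost such oval. A centre has at least $ca^2/(\ln L)^2$ sites, so the first condition has probability at least $c$. By Theorem~\ref{thm arm}, the second has probability tending to $1$. Hence each centre is active with probability at least $c$.

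Let $\mathcal G$ be the $\sigma$-field generated by $G$, by the set of free sites, and by all the $\xi_z$ except those of the free sites of active centres. For an active centre $y$, let $S_y$ be the number of its free sites with $\xi_z>t_z$, and let $S=(S_y)$. Given $\mathcal G$, the $S_y$ are independent. Each is a sum of at least $a$ independent Bernoulli variables with parameters in $[c,1-c]$, so its atoms have mass $O(a^{-1/2})$. Therefore
\begin{equation}\label{eq gain}
H(S\mid\mathcal G)\geq ck\ln a .
\end{equation}
Moreover, $W(\tilde F,Q)$ is obtained from a $\mathcal G$-measurable forest by adding $S_y$ empty ovals inside each $O_y$.

\emph{Reading $S$ from the forest.} Add a root to this forest, and let $\mathcal T$ be the subtree formed by the root, the $O_y$ and their ancestors. It is $\mathcal G$-measurable. Let $n(v)$ be the number of children of $v$ in $\mathcal T$. We claim that, given $\mathcal G$, at most $\prod_vn(v)!$ values of $S$ yield the same unlabelled forest.

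We argue from the root downwards. Suppose that the type of the full subtree below $v$ is known. The subtrees of the children of $v$ that are not in $\mathcal T$ are determined by $\mathcal G$. Removing them leaves the multiset of the types of its children in $\mathcal T$, and there are at most $n(v)!$ ways to assign these types. At a leaf $O_y$, the number of vertices of the subtree determines $S_y$. This proves the claim, and it follows that
\begin{equation}\label{eq loss}
H\big(S\mid W(F,Q),\mathcal G\big)\leq C+\E\sum_v\ln\big(n(v)!\big).
\end{equation}

\emph{Bounding the ambiguity.} Let $\Lambda=(\ln L)^B$ for a large constant $B$. Call a vertex of $\mathcal T$ \emph{light} if it has fewer than $\Lambda$ leaves below it. Let $Y$ be the number of light vertices without a light ancestor. Summing over the vertices with at least one child, we have $\sum(n(v)-1)\leq k$, and the same sum over those that are not light is at most $Y$. Since $\ln n!\leq(n-1)\ln n$, we obtain
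\[
\sum_v\ln\big(n(v)!\big)\leq k\ln\Lambda+Y\ln k .
\]

Tile the plane by squares of side $a^2\Lambda^{1/8}$. Call a tile \emph{good} if $\tilde F$ has an oval inside $Q$, of diameter at most $a^2\Lambda^{1/4}$, that surrounds the $a^2$-neighbourhood of the tile. By Theorem~\ref{thm arm} and~\eqref{eq stability}, a tile fails to be good with probability $O(\Lambda^{-\nu/8})$, unless it is within $a^2\Lambda^{1/4}$ of $\partial Q$. The latter tiles contain $O(k/\Lambda)$ centres.

The oval of a good tile surrounds $O(\Lambda^{1/2})$ centres. All the active centres of the tile therefore lie below a single light vertex. Thus $Y$ is at most the number of tiles meeting $Q$ plus the number of centres in bad tiles, and
\[
\E Y\leq Ck\big(\Lambda^{-1/4}+\Lambda^{-\nu/8}\big).
\]
For large $B$, the right-hand side of~\eqref{eq loss} is then $O(k\ln\ln L)$. Together with~\eqref{eq gain}, this gives
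\[
H_L\geq H(S\mid\mathcal G)-H\big(S\mid W(F,Q),\mathcal G\big)\geq c\,\theta k\ln L-Ck\ln\ln L ,
\]
which exceeds $L^{2-4\theta}$ for large $L$.
\end{proof}

\subsection{Conclusion of the proof}

Choose $\theta$ with $4\theta<c_1$. Proposition~\ref{prop positive} and~\eqref{eq rate} give $h\geq2\pi L^{-4\theta}-CL^{-c_1}$, which is positive for large $L$. This proves Theorem~\ref{thm entropy} for isotopy classes.

The classes $\mathcal I$ such that $\mu_d(\mathcal I\cap\Omega_d)<\frac12\mu_d(\mathcal I)$ have total measure at most $2(1-\mu_d(\Omega_d))$. If $f_d$ lies in $\Omega_d$ and in none of these classes, then Theorem~\ref{thm main} gives
\[
\tfrac12\,\mu_d(\mathcal I(f_d))\leq\mu_d(\mathcal C(f_d))\leq\mu_d(\mathcal I(f_d)).
\]
This proves the statement for chambers.

\section{Proofs of the corollaries}\label{sec cor}

\subsection{Proof of Corollary~\ref{cor count}}

Let $\epsilon>0$. By Theorem~\ref{thm entropy}, the chambers whose measure lies between $e^{-(h+\epsilon)d}$ and $e^{-(h-\epsilon)d}$ have total measure $1-o(1)$. There are at most $e^{(h+\epsilon)d}$ of them, which gives the upper bound. Any family of chambers of total measure at least $\beta$ contains at least $(\beta-o(1))e^{(h-\epsilon)d}$ of them, which gives the lower bound.

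\subsection{Proof of Corollary~\ref{cor monodromy}}

Let $\Omega_d$ be the set defined in Section~\ref{sec main}, and let $P$ be the truncation of $f\in\Omega_d$. The first statement is Theorem~\ref{thm stable} with $P'=P$.

For the second, the proof of Proposition~\ref{prop normal form} joins $P$ to an opening of $B_1T_{X_1}$, whose solitary zeros correspond to the empty ovals of $P$. The segment from this opening to $B_1T_{X_1}$ contracts all of them at once. In both cases, a small perturbation of the path avoids the curves with non-real singular points, except at the final point of the contraction.

\end{document}
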